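\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=20truemm,right=20truemm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
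\newcommand{\U}{\operatorname{U}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\inv}{^{-1}}

\title{Nilpotence of Hecke operators on Siegel modular forms modulo 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the nilpotence theorem of Serre and Tate for modular forms modulo 2 extends to Siegel modular forms of degree $g$ if and only if $g\leq6$.
For $g\leq 6$ it holds in all weights and all 2-power levels, and for $g\geq7$ it fails already for scalar valued cusp forms of level one.
The proof combines Smith theory with the mass formulae for definite unitary groups.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Intr}
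Serre conjectured, and Tate \cite{tate} proved, that the Hecke operators $T(p)$ at odd primes are locally nilpotent on elliptic modular forms of level one modulo 2.
The same is true in level $2^m$ \cite{ot}.
This fact underlies the description of the mod 2 Hecke algebra by Nicolas-Serre \cite{ns}, and many congruences for Fourier coefficients.

In this paper we determine the degrees in which Siegel modular forms have the same property.
Let $\calH_g$ be the Hecke ring of $\Sp_{2g}$ away from 2, and let $\deg T$ be the number of cosets in $T\in\calH_g$.
Our first result is the following.
\begin{thm}\label{A}
Let $g\leq6$, and let $F$ be a Siegel Hecke eigenform of degree $g$, of any scalar or vector weight, and of level $\Gamma_g(2^m)$ for some $m\geq0$.
Then its eigenvalues satisfy
\begin{equation}\label{cong}
\lambda_F(T)\equiv\deg T \qquad (T\in\calH_g)
\end{equation}
modulo every prime above 2.
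\end{thm}
The congruence \eqref{cong} says that all Satake parameters of $F$ at odd primes are congruent to 1.
Thus, whenever a standard 2-adic Galois representation is attached to $F$, its image is a pro-2 group.
The second result shows that the bound on $g$ is exact.
\begin{thm}\label{B}
For every $g\geq7$, there is a scalar valued cuspidal Hecke eigenform for $\Sp_{2g}(\Z)$ which does not satisfy \eqref{cong}.
\end{thm}

We briefly describe the earlier work.
Tate used discriminant bounds to show that $\Gal(\overline{\Q}/\Q)$ has no irreducible two-dimensional mod 2 representation unramified outside 2.
Moon \cite{moon} and Ghitza-Yamauchi \cite{gy} carried this method further.
Under the generalized Riemann hypothesis, \cite{gy} reaches dimension 4, which covers the Galois representations attached to forms of degree 2.
Degree $g$ would require dimension $2g$, and we know of no earlier proof of \eqref{cong} for all forms of any degree $g\geq3$, even a conditional one.
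In the opposite direction, the number fields of Harbater \cite{har} and Demb\'el\'e \cite{dem} give nontrivial semisimple mod 2 representations of dimension 16 which are unramified outside 2.
So the congruence was not to be expected in large degree.
Our proof of Theorem \ref{A} uses neither Galois representations nor discriminant bounds, and both theorems are unconditional.

After stating the results precisely in \S\ref{Main}, we introduce in \S\ref{Def} the definite unitary groups with which we work, and recall their mass formulae.
The use of such groups for questions of restricted ramification was proposed by Gross \cite{gr98}.

The main argument is in \S\ref{Smith}.
Treumann-Venkatesh \cite{tv} used Smith theory to lift mod $p$ Hecke eigenvalues from the fixed group of an automorphism of order $p$.
We use their Brauer homomorphism also in the reverse direction.
If every class at a pro-2 level has a noncentral automorphism, then \emph{every} system of eigenvalues modulo 2 comes from a smaller group.
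The mass formula supplies these automorphisms for the compact form of $\Sp_{2g}$ when $g\leq6$, and for all the smaller groups that arise from it.

In \S\ref{SS} we pass between Siegel modular forms and the compact form of $\Sp_{2g}$ by restriction to the superspecial locus.
This method is due to Serre \cite{ser} and Ghitza \cite{ghi}.
Ghitza's theorem assumes a level $N\geq3$ prime to the characteristic, so we give the modifications needed in level $2^m$ and in level one.

In \S\ref{Seven} we prepare the proof of Theorem \ref{B}.
An Euler characteristic computation in the manner of Gross-Pollack \cite{gp} shows that the unitary group in seven variables over $\Q(\sqrt{-2})$ has an automorphic representation which is Steinberg at 2 and unramified elsewhere.
Its eigenvalues cannot be trivial modulo 2.
All numerical computations are displayed and can be checked by hand.
The proofs are completed in \S\ref{Proof}.

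\begin{notation}
We fix a prime $\frakP$ of $\overline{\Q}\subset\C$ above 2, and write $\F=\overline{\F}_2$ for its residue field.
Let $\A_f$ be the ring of finite adeles of $\Q$, let $\A^{(2)}$ be its part away from 2, and put $\hat{\Z}^{(2)}=\prod_{p\neq2}\Z_p$.
We write $D$ for Hamilton's quaternion algebra over $\Q$, and $\calO_D$ for the Hurwitz order.
The maximal real subfield of a CM field $M$ is $M^+$.
A primitive $m$-th root of unity is $\zeta_m$, and $\Phi_m$ is the $m$-th cyclotomic polynomial.
For a finite set $Y$, let $\F^Y$ be the space of functions $Y\to\F$.
\end{notation}

\section{Main theorem}\label{Main}
\subsection{Hecke operators}
Let $G$ be a connected reductive group over $\Z[\frac12]$, and put $K=G(\hat{\Z}^{(2)})$.
The Hecke ring $\calH(G)$ consists of the compactly supported functions $T:K\backslash G(\A^{(2)})/K\to\Z$.
It is commutative, and it acts on right $K$-invariant functions by
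\begin{equation*}
(Tf)(x)=\sum_{a\in G(\A^{(2)})/K}T(a)f(xa).
\end{equation*}
The eigenvalue of $T$ on constant functions is $\deg T$.
We put $\calH_g=\calH(\Sp_{2g})$.

Suppose that $G$ is split at an odd prime $p$.
The Satake isomorphism is defined over $\Z[p^{\pm1/2}]$, and $p^{1/2}\equiv1 \bmod\frakP$.
Hence the homomorphisms from the local Hecke ring at $p$ to $\F$ correspond to the Weyl group orbits of $\F$-points of the dual torus.
The homomorphism $\deg$ corresponds to the identity element.

\subsection{Statement of the results}
Let $\Gamma_g(2^m)\subset\Sp_{2g}(\Z)$ be the principal congruence subgroup, and let $\rho$ be a rational representation of $\GL_g$.
We write $M_\rho(\Gamma_g(2^m))$ for the space of holomorphic Siegel modular forms of weight $\rho$.
In weight $\det^k$ we write $M_k$, and $S_k$ for the cusp forms.
The ring $\calH_g$ acts on these spaces through the adelic lifts, and preserves their $\overline{\Q}$-structures.
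A Hecke eigenform is a nonzero common eigenvector of $\calH_g$.

\begin{thm}\label{main}
For $g\geq1$, the following conditions are equivalent.
\begin{enumerate}
\item[(1)] $g\leq6$.
\item[(2)] For all $\rho$ and $m$, every Hecke eigenform in $M_\rho(\Gamma_g(2^m))$ satisfies \eqref{cong} modulo $\frakP$.
\item[(3)] For all $k$, every Hecke eigenform in $S_k(\Sp_{2g}(\Z))$ satisfies \eqref{cong} modulo $\frakP$.
\end{enumerate}
\end{thm}

Since $\frakP$ is arbitrary, this contains Theorems \ref{A} and \ref{B}.
For the classical operators $T(p)$ of similitude $p$, it has the following consequence.

\begin{cor}\label{nil}
Let $g\leq6$ and $d=\dim M_k(\Sp_{2g}(\Z))$.
If $F\in M_k(\Sp_{2g}(\Z))$ has Fourier coefficients in $\Z_{(2)}$, then
\begin{equation*}
F|T(p_1)T(p_2)\cdots T(p_{td})\equiv0 \pmod{2^t}
\end{equation*}
for every $t\geq1$ and all odd primes $p_1,\ldots,p_{td}$, distinct or not.
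\end{cor}

\section{Definite unitary groups and mass formulae}\label{Def}
\subsection{Lattices and eigensystems}
Let $B$ be either $D$ or a CM subfield of $\bigcup_a\Q(\zeta_{2^a})$, and put $R_B=\calO_B[\frac12]$.
By a \emph{lattice over $B$} we mean a finitely generated projective right $R_B$-module $L$ with a totally positive definite unimodular hermitian form.
We regard its unitary group $\U(L)$ as a connected reductive group over $\Z[\frac12]$, by restriction of scalars if necessary.

At an odd prime, there is only one unimodular hermitian lattice of a given rank.
The space $L\otimes\Q$ also depends only on the rank.
For $B=D$ this is well known.
For a field it follows from Landherr's theorem and the product formula, because there is only one place above 2.
Thus the lattices of rank $n$ form one genus, and the notions below depend only on $n$ and $B$.
We write $\U_n(B)$ for $\U(R_B^n)$.

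For a finite product $G$ of such groups, put
\begin{equation*}
X_G=G(\Q)\backslash G(\A_f)/K,\qquad K=G(\hat{\Z}^{(2)}).
\end{equation*}
This is a profinite set with a right action of $G(\Q_2)$.
A compact open subgroup $I\subset G(\Q_2)$ has finitely many orbits, and the stabilizer $I_x$ of each point $x$ is finite.

\begin{defn}
An eigensystem of $G$ is a homomorphism $\theta:\calH(G)\to\F$ which occurs on a nonzero locally constant function $X_G\to\F$.
We say that $G$ is Eisenstein if $\deg$ is its only eigensystem.
\end{defn}

Equivalently, each $T-\deg T$ is nilpotent on $\F^{X_G/J}$ for all compact open $J\subset G(\Q_2)$.
A product of Eisenstein groups is Eisenstein.

\subsection{Mass formulae}
In this subsection, $G$ is the unitary group of a totally definite hermitian space of rank $n$ over $D$, or over an arbitrary CM field $M$.
We regard it as a group over $F_0=\Q$ or $F_0=M^+$ respectively, and put $d=[F_0:\Q]$.
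Set
\begin{equation*}
(\tau,\ell_i)=
\begin{cases}
(1,\ \zeta(1-2i)),&\text{over $D$},\\
(2,\ L(1-i,\epsilon^i)),&\text{over $M$},
\end{cases}
\end{equation*}
where $\epsilon$ is the quadratic character of $M/M^+$.
We also put
\begin{equation*}
u_n(M)=\prod_{i=1}^n 2^{-d}L^{(2)}(1-i,\epsilon^i),
\end{equation*}
where $L^{(2)}$ is the $L$-function without its Euler factors above 2.

For a parahoric subgroup $P$ at a finite place $v$, let $|P|'$ be the part prime to $v$ of the order of its finite reductive quotient.
Let $e_v=\pm1$ be the Kottwitz sign of $G$ at $v$, and let $\chi$ denote the rational Euler characteristic of a group.

\begin{thm}[{\cite[Theorems 5.5 and 9.9]{gr97}, \cite[\S2]{ghy}}]\label{mass}
There are Haar measures $\nu_v$ on the groups $G(F_{0,v})$ with the following properties.
\begin{enumerate}
\item[(1)] If $P$ is parahoric, then $\nu_v(P)=|P|'/|P^*|'$, where $P^*$ is the special parahoric subgroup of the quasi-split inner form chosen in \cite{gr97}.
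In particular, hyperspecial subgroups have volume 1.
\item[(2)] If $K'=\prod_vK_v$ is a compact open subgroup of the finite adelic group, then
\begin{equation*}
\sum_x \frac{1}{|G(F_0)\cap xK'x\inv|}=\tau\prod_{i=1}^n2^{-d}|\ell_i|\cdot\prod_v\nu_v(K_v)\inv.
\end{equation*}
\item[(3)] Suppose that $M$ has only one place above 2.
If $K'=\prod_{v\nmid2}K_v$ is a compact open subgroup of the finite adelic group away from 2, then
\begin{equation*}
\sum_x \chi(G(F_0)\cap xK'x\inv)=u_n(M)\prod_{v\nmid2}e_v\,\nu_v(K_v)\inv.
\end{equation*}
\end{enumerate}
In (2) and (3), $x$ runs over the $(G(F_0),K')$-double cosets in the adelic group concerned.
\end{thm}

\section{Smith theory}\label{Smith}
\subsection{The Brauer homomorphism}
Let a finite 2-group $P$ act on a finite set $Y$, and let $Q\subset P$ be a subgroup.
For $\phi\in\F^{Y^Q}$, let $\tilde\phi\in\F^Y$ be its extension by zero.
It is $Q$-invariant.
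Define
\begin{equation*}
\br_Q:\End_P(\F^Y)\longrightarrow\End(\F^{Y^Q}),\qquad \br_Q(T)\phi=(T\tilde\phi)|_{Y^Q}.
\end{equation*}
The next lemma is standard in modular representation theory (cf.\ \cite{broue}).

\begin{lem}\label{brauer}
\begin{enumerate}
\item[(1)] The map $\br_Q$ is a ring homomorphism.
\item[(2)] If $e\in\End_P(\F^Y)$ is a nonzero idempotent, then there is $y\in Y$ such that $\br_Q(e)\neq0$ for every subgroup $Q$ fixing $y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The matrix of $\br_Q(T)$ is the submatrix of $T$ indexed by $Y^Q$.
For $x,y\in Y^Q$, the terms of $\sum_zS_{xz}T_{zy}$ are constant on $Q$-orbits.
The orbits outside $Y^Q$ have even size, so they contribute zero.

(2) A transitive permutation module of $P$ over $\F$ has a one-dimensional socle, so it is indecomposable.
By the Krull-Schmidt theorem, the image of $e$ has a direct summand isomorphic to $\F^O$ for some orbit $O\subset Y$.
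Hence there are $a,b\in\End_P(\F^Y)$ such that $bea$ is the coordinate projection onto $\F^O$.
If $Q$ fixes a point of $O$, then $\br_Q(bea)\neq0$, and we conclude by (1).
\end{proof}

\subsection{Descent to centralizers}
Let $G=\U_n(B)$, and let $\mu$ be the group of roots of unity in the center of $B$.
It is a central 2-subgroup of $G(\Q)$, and its image in $G(\Q_2)$ acts trivially on $X_G$.

\begin{lem}\label{cent}
Let $L$ be a lattice of rank $n$ over $B$, where $B=D$ or $B=\Q(\zeta_{2^a})$ with $a\geq2$.
Let $\gamma\in\Aut(L)$ satisfy $\gamma\notin\mu$ and $\gamma^2\in\mu$.
Then the centralizer $H$ of $\gamma$ in $\U(L)$ is of one of the following types:
\begin{enumerate}
\item[(a)] $\U_{n'}(B)\times\U_{n-n'}(B)$, with $0<n'<n$;
\item[(b)] $\U_n(\Q(\zeta_4))$, if $B=D$;
\item[(c)] $\U_{n/2}(\Q(\zeta_{2^{a+1}}))$, if $B=\Q(\zeta_{2^a})$.
\end{enumerate}
Moreover, the set of fixed points of $\gamma$ on $\U(L)(\A^{(2)})/\U(L)(\hat{\Z}^{(2)})$ is $H(\A^{(2)})/H(\hat{\Z}^{(2)})$.
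\end{lem}
\begin{proof}
Recall that 2 is invertible in $R_B$.
If $\gamma^2=\xi^2$ with $\xi\in\mu$, then $L$ is the orthogonal sum of the eigenlattices for $\xi$ and $-\xi$.
This is case (a).

If $B=D$ and $\gamma^2=-1$, put $L'=\{v\in L\mid\gamma v=vi\}$, where $1,i,j,ij$ is the usual basis of $D$.
Then $L=L'\oplus L'j$, and the values of the form on $L'$ commute with $i$.
So $L'$ is a lattice over $\Q(i)$, and $H=\U(L')$.
This is case (b).

In the remaining case, $R_B[\gamma]\cong R_{B'}$ with $B'=\Q(\zeta_{2^{a+1}})$.
This ring is \'etale over $R_B$, so the form on $L$ is the trace of a unique unimodular form over $R_{B'}$.
This is case (c).

The cosets in the last assertion parametrize families of unimodular lattices in the spaces $L\otimes\Q_p$, $p\neq2$.
The same three constructions identify the $\gamma$-stable ones with the unimodular lattices in the hermitian spaces defining $H$.
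The group $H(\Q_p)$ permutes these transitively.
\end{proof}

\begin{prop}\label{down}
Let $G=\U_n(B)$ with $B$ as in Lemma \ref{cent}, and let $I\subset G(\Q_2)$ be a compact open pro-2 subgroup containing $\mu$.
Assume that $I_x\neq\mu$ for all $x\in X_G$, and that the groups in Lemma \ref{cent} are Eisenstein.
Then $G$ is Eisenstein.
\end{prop}
\begin{proof}
Let $\theta$ be an eigensystem of $G$.
Choose an open normal subgroup $J\subset I$ which acts freely on $X_G$, and such that $\theta$ occurs in $\F^Y$, where $Y=X_G/J$.
Put $P=I/J$.
Let $e\in\End_P(\F^Y)$ be the projector onto the generalized $\theta$-eigenspace.
Take $y=xJ$ as in Lemma \ref{brauer} (2).
Since $I_x/\mu$ is a nontrivial 2-group, there is $u\in I_x$ with $u\notin\mu$ and $u^2\in\mu$.
Let $Q\subset P$ be generated by the image of $u$.
Then $\br_Q(e)\neq0$.

Let $T\in\calH(G)$.
A power of $T-\theta(T)$ kills $e$, so $\theta(T)$ is an eigenvalue of $\br_Q(T)$.
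It is therefore enough to prove that $\br_Q(T)-\deg T$ is nilpotent.

Let $y'\in Y^Q$ be represented by $z\in G(\A_f)$.
Then the point $[z]\in X_G$ is fixed by some $u'\in uJ$.
The element $u'^2u^{-2}\in J$ also fixes $[z]$, so $u'^2=u^2\in\mu$.
If $u'$ were in $\mu$, then $u\inv u'\in J$ would fix $x$, and we would get $u=u'\in\mu$.
Hence $u'\notin\mu$.
Write
\begin{equation*}
\gamma z=zu'\kappa,\qquad\gamma\in G(\Q),\quad\kappa\in K.
\end{equation*}
The component at 2 shows that $\gamma\notin\mu$ and $\gamma^2\in\mu$.
The other components show that $\gamma$ preserves the lattice $zR_B^n$.
Let $H$ be its centralizer, as in Lemma \ref{cent}.
For $h\in H(\A_f)$ we have $hzu'\kappa=\gamma hz$.
Thus $h\mapsto hz$ defines a locally constant map $\iota:X_H\to Y^Q$ whose image contains $y'$.

For $\phi\in\F^{Y^Q}$, we have
\begin{equation}\label{key}
(\br_Q(T)\phi)(\iota(h))=\sum_{a\in G(\A^{(2)})/K}T(a)\,\tilde\phi(hza).
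\end{equation}
The summand does not change under $a\mapsto\kappa a$, because $hz\kappa a=\gamma hzau'^{-1}$ and $\tilde\phi$ is $Q$-invariant.
Since $\kappa$ has 2-power order, only the cosets fixed by $\kappa$ contribute.
By Lemma \ref{cent}, these are the cosets $z\inv bzK$ with $b\in H(\A^{(2)})$.
Define $T_H\in\calH(H)$ by $T_H(b)=T(z\inv bz)$.
We obtain
\begin{equation*}
\iota^*\circ\br_Q(T)=T_H\circ\iota^*,\qquad\deg T_H\equiv\deg T\pmod2,
\end{equation*}
where the congruence follows by the same counting.
As $H$ is Eisenstein, $\iota^*\circ(\br_Q(T)-\deg T)^N=0$ for large $N$.
The images of finitely many maps $\iota$ cover $Y^Q$, so $\br_Q(T)-\deg T$ is nilpotent.
\end{proof}

\begin{thm}\label{eis}
The following groups are Eisenstein:
\begin{equation*}
\U_n(D)\quad(n\leq6),\qquad\U_n(\Q(\zeta_4))\quad(n\leq6),\qquad\U_n(\Q(\zeta_8))\quad(n\leq3),\qquad\U_1(\Q(\zeta_{16})).
\end{equation*}
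\end{thm}
\begin{proof}
First let $G=\U_1(B)$, where $B$ is one of the three fields.
By Hilbert's Theorem 90, the group $X_G$ is a quotient of $B^\times\backslash(B\otimes\A_f)^\times/\prod_{v\nmid2}\calO_{B,v}^\times$.
This is a pro-2 group, since $B$ has class number one and residue field $\F_2$ at 2.
Every Hecke operator is an integral combination of translations, and translations are unipotent.
So $G$ is Eisenstein.

For the other groups we use induction on the dimension.
The centralizers in Lemma \ref{cent} are products of groups in the list which have smaller dimension.
So it suffices to find $I$ as in Proposition \ref{down}.

Let $I_0$ be a Sylow pro-2 subgroup of a parahoric subgroup $P$ of $G(\Q_2)$, and put $I=\mu I_0$.
The index of $I_0$ in $P$ is $|P|'$, so its volume is $1/|P^*|'$.
The reductive quotient of $P^*$ is a group of type $B$ or $C$ over $\F_2$.
Its rank is $n$ over $D$, and $\lfloor n/2\rfloor$ over a field.
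A group of this type and of rank $r$ has $|P^*|'=\prod_{i=1}^r(4^i-1)$.
Theorem \ref{mass} (2) now gives
\begin{equation}\label{bound}
\sum_{x\in X_G/I}\frac1{|I_x|}\leq\sum_{x\in X_G/I_0}\frac1{|(I_0)_x|}=\tau\,c_1c_2\cdots c_n.
\end{equation}
Here $c_i=\frac12|\ell_i|(4^i-1)$ over $D$.
Over a field, $c_i=2^{-d}|\ell_i|$ for odd $i$, and $c_i=2^{-d}|\ell_i|(2^i-1)$ for even $i$.
The values are as follows.
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cccccc}
B&\tau|\mu|&c_1&c_2&c_3&c_4&c_5&c_6\\\hline
D&2&\frac18&\frac1{16}&\frac18&\frac{17}{32}&\frac{31}8&\frac{691}{16}\\
\Q(\zeta_4)&8&\frac14&\frac18&\frac14&\frac1{16}&\frac54&\frac18\\
\Q(\zeta_8)&16&\frac18&\frac1{16}&\frac38&&&
\end{array}
\end{equation*}
Apart from the tori already treated, we find $\tau|\mu|c_1\cdots c_n\leq\frac14$ in every case.
For example, for $\U_6(D)$ this number is $17\cdot31\cdot691/2^{21}<0.18$.
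Hence \eqref{bound} shows that $|I_x|\geq4|\mu|$ for every $x$.
\end{proof}

\begin{rem}
Over $D$ the next factor is $c_7=5461/8$.
Then $\tau|\mu|c_1\cdots c_7$ exceeds 118, and the argument stops.
\end{rem}

\subsection{Lifting from $\Q(\sqrt{-2})$}
From now on, put $E=\Q(\sqrt{-2})$.
The following is a case of the lifting of \cite{tv}.
We include a proof, since we need to keep the level at all odd primes.

\begin{prop}\label{up}
Let $p$ be an odd prime which splits in $E$.
Suppose that $\U_n(E)$ has an eigensystem $\theta$ whose restriction to the Hecke ring at $p$ is not $\deg$.
Then $\U_g(D)$ is not Eisenstein for any $g\geq n$.
\end{prop}
\begin{proof}
Embed $E$ in $D$ by $\sqrt{-2}\mapsto i+j$.
Let $Q$ be the 2-group of automorphisms of $G=\U_g(D)$ generated by the conjugations by $(i+j)1_g$ and $\diag(1_n,-1_{g-n})$.
Its fixed group is $H=\U_n(E)\times\U_{g-n}(E)$.

At $p$, we have $G=\Sp_{2g}$, and $H=\GL_n\times\GL_{g-n}$ is a Levi subgroup.
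The group $Q$ acts by conjugation by diagonal elements of $\GSp_{2g}(\Z_p)$.
By the Cartan decomposition it fixes every element $T$ of the Hecke ring at $p$.
Let $N$ be the unipotent radical of a parabolic subgroup with Levi subgroup $H$, and put $K_p=G(\Z_p)$.
Then $G(\Q_p)/K_p$ is the disjoint union of the $Q$-stable sets $N(\Q_p)bK_p/K_p$, with $b\in H(\Q_p)/H(\Z_p)$.
We have $N^Q=1$, and $H^1(Q,-)$ is trivial on pro-$p$ groups.
Hence $bK_p$ is the only fixed point in its set.
It follows that $T|_H$ is congruent modulo 2 to the constant term of $T$ along $N$.

Extend $\theta$ to $H$ by $\deg$ on the second factor, and let $f$ be an eigenfunction on $X_H$.
If $(\alpha_1,\ldots,\alpha_n)$ is the Satake parameter of the original $\theta$ at $p$, then the homomorphism $\theta':T\mapsto\theta(T|_H)$ has parameter $(\alpha_1,\ldots,\alpha_n,1,\ldots,1)$.
So $\theta'\neq\deg$.

The map $X_H\to X_G$ is injective.
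Indeed, if $h'=\gamma h\kappa$ with $h,h'\in H(\A_f)$, $\gamma\in G(\Q)$ and $\kappa\in K$, then the component at 2 shows that $\gamma\in H(\Q)$.
Thus $f$ extends to a locally constant function on $X_G$.
Choose a $Q$-stable compact open subgroup $J\subset G(\Q_2)$ which fixes this extension, and put $Y=X_G/J$.
We get a map $\iota:X_H\to Y^Q$, and $f$ lies in the image of $\iota^*$.

In the sum \eqref{key} with $z=1$, the summand is constant on the $Q$-orbits of cosets.
Therefore $\iota^*\circ\br_Q(T)=T|_H\circ\iota^*$.
So $\theta'$ factors through the $\F$-algebra generated by the Hecke operators at $p$ on $\F^Y$.
It thus has an eigenvector in $\F^Y$, and by commutativity it extends to an eigensystem of $G$.
\end{proof}

\section{Siegel modular forms and the superspecial locus}\label{SS}
In this section $G=\U_g(D)$.
We identify $G(\A^{(2)})$ with $\Sp_{2g}(\A^{(2)})$, and $\calH(G)$ with $\calH_g$.

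\subsection{The superspecial locus}
Let $\calO$ be the ring of integers of a finite extension of $W(\F)[\frac12]$.
We embed $\overline{\Q}$ in an algebraic closure of this field by means of $\frakP$.
For odd $N\geq3$, let $\calA_N$ be the moduli scheme over $\calO$ of principally polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure.
It is smooth with geometrically connected fibers \cite{fc}.
Let $\calE$ be the Hodge bundle, and put $\omega=\det\calE$.
The group $\Sp_{2g}(\A^{(2)})$ acts on the tower $(\calA_N)_N$ by prime-to-2 quasi-isogenies.
For an equivariant sheaf, $\calH_g$ acts on the $K$-invariant sections over the tower.
These are the $\Sp_{2g}(\Z/3\Z)$-invariant sections over $\calA_3$.

Let $A_0$ be the $g$-th power of the supersingular elliptic curve over $\F$, with the product polarization.
Put $K_2=\U_g(\calO_D\otimes\Z_2)$ and $\Gamma=G(\Q)\cap K_2$.
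The superspecial points of the tower form the set $\Sigma=\Gamma\backslash\Sp_{2g}(\A^{(2)})$; see \cite{iko,ghi}.
By weak approximation,
\begin{equation*}
X_G=\Gamma\backslash\bigl(K_2\times\Sp_{2g}(\A^{(2)})/K\bigr).
\end{equation*}
Suppose that an equivariant vector bundle on $\Sigma$ has fiber $V$ at $A_0$, and that the action of $\Gamma$ on $V$ extends to a smooth action of $K_2$.
Then its $K$-invariant sections form the Hecke module
\begin{equation*}
M(V)=\{f:X_G\to V\mid f(xu)=u\inv f(x)\text{ for }u\in K_2\}.
\end{equation*}

Let $V_0$ be the cotangent space of $A_0$.
The group $K_2$ acts on $V_0$ through a subgroup $\overline{K}_2\subset\GL_g(\F_4)$, with pro-2 kernel.
Let $\calI$ be the ideal of the reduced superspecial locus in the special fiber.
By the Kodaira-Spencer isomorphism, the fiber of $\calI^r/\calI^{r+1}$ at $A_0$ is $\Sym^r(\Sym^2V_0)$.

\subsection{Comparison of eigenvalues}
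\begin{prop}\label{toG}
If $F\in M_\rho(\Gamma_g(2^m))$ is a Hecke eigenform, then $\lambda_F$ is $\frakP$-integral, and its reduction is an eigensystem of $G$.
\end{prop}
\begin{proof}
We may assume that $F$ is defined over a number field, and that $\calO[\frac12]$ contains this field and $\zeta_{2^m}$.
Let $\calE_\rho$ be the bundle attached to $\calE$ and to an integral form of $\rho$.
Let $A$ be the universal abelian scheme, and let $\pi$ be the structure map of the finite flat scheme $A[2^m]^{2g}$ over $\calA_N$.
Then
\begin{equation*}
\calV=\pi_*\calO_{A[2^m]^{2g}}\otimes\calE_\rho
\end{equation*}
is an equivariant vector bundle on the tower.
On the generic fiber, the scheme of symplectic level $2^m$ structures is open and closed in $A[2^m]^{2g}$.
Extending $F$ by zero, we regard it as a $K$-invariant section of $\calV[\frac12]$.

Scale $F$ so that it is a section of $\calV$ with nonzero reduction $\overline{F}$.
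Since $TF$ is also a section of $\calV$, the eigenvalues are integral.
The special fiber of $\calA_3$ is integral, so there is a largest $r$ such that $\overline{F}$ is a section of $\calI^r\calV$.
The image of $\overline{F}$ in $\calI^r\calV/\calI^{r+1}\calV$ is a nonzero eigenvector.
It lies in $M(V)$, where
\begin{equation*}
V=\Sym^r(\Sym^2V_0)\otimes\F\bigl[A_0[2^m]^{2g}\bigr]\otimes\rho(V_0).
\end{equation*}
Here the middle factor is the coordinate ring, and $K_2$ acts on $V$ through a finite quotient.
Composing with a suitable linear form on $V$, we obtain a nonzero locally constant eigenfunction on $X_G$.
\end{proof}

\begin{prop}\label{fromG}
Let $g\geq2$, and let $\theta$ be an eigensystem of $G$.
Then there are a power $q$ of 2, a weight $k$, and a Hecke eigenform $F\in S_k(\Sp_{2g}(\Z))$ such that $\lambda_F(T)\equiv\theta(T)^q$ for all $T\in\calH_g$.
\end{prop}
\begin{proof}
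The $\theta$-eigenspace is a nonzero smooth representation of $K_2$ over $\F$.
It has a nonzero vector fixed by the pro-2 kernel of $K_2\to\overline{K}_2$.
Hence $\theta$ occurs in $M(V)$ for some irreducible representation $V$ of $\overline{K}_2$.

The group $\overline{K}_2$ acts faithfully on $\Sym^2V_0$, since $\F$ has characteristic 2.
By the normal basis theorem, applied to the fraction field, the symmetric algebra of $\Sym^2V_0$ contains the regular representation.
Therefore $V$ embeds in $\Sym^r(\Sym^2V_0)$ for some $r$.
Also $\det^3$ is trivial on $\GL_g(\F_4)$.
So for every $a\geq1$ there is a nonzero $K$-invariant section $f$ of $\omega^{3a}\otimes\calI^r/\calI^{r+1}$ with eigenvalues $\theta$.

The bundle $\omega$ is ample on the minimal compactification of $\calA_3$ \cite[Chapter V]{fc}, and the superspecial locus is finite and disjoint from the boundary.
Take $a$ large.
By Serre's vanishing theorem, there is a cusp form $F_1$ over $\calO$ of level 3 and weight $3a$ whose reduction is a section of $\calI^r\omega^{3a}$ with leading term $f$.

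Put $\Delta=\Sp_{2g}(\Z/3\Z)$, and let $q$ be the largest power of 2 dividing $|\Delta|$.
Let $F_2$ be the $q$-th elementary symmetric function of the forms $\delta F_1$, $\delta\in\Delta$.
It is a cusp form of level one and weight $k=3aq$.
Each $\delta F_1$ has leading term $f$.
Hence the reduction of $F_2$ is a section of $\calI^{rq}\omega^k$ with leading term
\begin{equation*}
\binom{|\Delta|}{q}f^q=f^q\neq0.
\end{equation*}
In characteristic 2 we have $T(f^q)=(Tf)^q=\theta(T)^qf^q$.

The cusp forms over $\calO$ of level one and weight $k$ whose reduction is a section of $\calI^{rq}\omega^k$ form a finite free $\calO$-module, which is stable under $\calH_g$.
We have found the eigenvalues $\theta(T)^q$ in a quotient of this module.
They therefore lift to characteristic zero, by the lemma of Deligne-Serre \cite[Lemme 6.11]{ds}.
\end{proof}

\section{The unitary group in seven variables over $\Q(\sqrt{-2})$}\label{Seven}
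\subsection{An Euler characteristic}
For $n\geq0$, put
\begin{equation*}
h_n=\sum_L\sum_i(-1)^i\dim H^i(\Aut(L),\Q),
\end{equation*}
where $L$ runs over the isometry classes of lattices of rank $n$ over $E$.
The group $\Aut(L)$ acts properly and cocompactly on the Bruhat-Tits building at 2.
By Brown's formula \cite{brown},
\begin{equation}\label{br}
h_n=\sum_{(L,\gamma)}\chi(\Aut(L,\gamma)),
\end{equation}
where the sum is over the isomorphism classes of pairs with $\gamma\in\Aut(L)$ of finite order.

We first treat elements of odd order.
Let $B$ be $E$, $\Q(\zeta_8)$ or $\Q(\zeta_{16})$, and assume that $n[B:E]\leq7$.
Let $a_n(B)$ be the sum of $\chi(\Aut(L,s))$ over the classes of pairs in which $L$ is a lattice of rank $n$ over $B$ and $s$ has odd order.
The characteristic polynomial of $s$ is $\prod_m\Phi_m^{n_m}$, with $m\in\{1,3,5,7,9\}$.

\begin{lem}\label{orb}
The contribution of $\prod_m\Phi_m^{n_m}$ to $a_n(B)$ is zero if $n_7>0$.
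Otherwise it is
\begin{equation*}
3^{[B:E]\,n_1(n_3+n_9)}\,\bigl(2-(-5)^{n_1}\bigr)^{n_5}\prod_mu_{n_m}(B(\zeta_m)).
\end{equation*}
\end{lem}
\begin{proof}
Put $M_m=B(\zeta_m)$.
The pair $(L\otimes\Q,s)$ is the orthogonal sum of the traces of definite hermitian spaces of rank $n_m$ over $M_m$.
Its automorphism group $H$ is the product of their unitary groups.
Since $M_m=M_m^+(\sqrt{-2})$, the extension $M_m/M_m^+$ is unramified at all odd places.

The places above 2 split in $M_7/M_7^+$, because $\sqrt{-7}\in\Q_2$.
If $n_7>0$, then $\Aut(L,s)$ is therefore commensurable with a group which has a direct factor $\Z$.
Its Euler characteristic is zero.

For $m=1,3,5,9$, the field $M_m$ has only one place above 2.
Prescribe the classes of $(L_p,s)$ at all odd $p$, where $L_p=L\otimes\Z_p$.
By Landherr's theorem they come from exactly one genus of pairs, the discriminants at 2 being determined by the product formula.
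By Theorem \ref{mass} (3), the contribution is thus $\prod_mu_{n_m}(M_m)\cdot\prod_{p\neq2}O_p$, where
\begin{equation*}
O_p=\sum_{(L_p,s)}\frac{e_p}{\nu_p(\Aut(L_p,s))}.
\end{equation*}
The sum is over the local classes with the given characteristic polynomial.
The sign $e_p$ and the measure $\nu_p$ are those of the corresponding group $H(\Q_p)$.

Suppose that $p$ divides no resultant of two distinct factors $\Phi_m$ which occur.
Then $L_p$ is an orthogonal sum of modular lattices of prescribed scale over the maximal orders of the algebras $M_m\otimes\Q_p$.
There is one class, and its group is hyperspecial.
So $O_p=1$.
It remains to consider $p=3$ and $p=5$.

The prime 3 is inert in $B^+$ and splits in $B/B^+$.
Let $\mathfrak{o}$ be the completion of $\calO_{B^+}$ at 3.
Then $O_3$ is the orbital integral at $s$ of the characteristic function of $\GL_n(\mathfrak{o})$.
We descend to the Levi subgroup whose blocks are the $\Phi_m$-parts.
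The orbital integral there is 1, because $\mathfrak{o}[X]/(\Phi_m)$ is a maximal order.
The descent factor is
\begin{equation*}
\prod_{m<m'}|\operatorname{Res}(\Phi_m,\Phi_{m'})|_{\mathfrak{o}}^{-n_mn_{m'}}=3^{[B:E]\,n_1(n_3+n_9)}.
\end{equation*}
Here we used that $\Phi_3$ and $\Phi_9$ cannot occur together.

Finally, let $p=5$ and $n_5>0$.
Then $B=E$ and $n_5=1$, and 5 is inert in $E$.
The $\Phi_3$-part splits off and contributes a factor 1, so we may discard it.
Let $\Lambda_1$ and $\Lambda_5$ be the kernels of $\Phi_1(s)$ and $\Phi_5(s)$ in $L_p$, and let $\#$ denote the dual lattice.
Since $L_p$ is unimodular, it is obtained by gluing along an $s$-equivariant anti-isometry
\begin{equation*}
\Lambda_1^\#/\Lambda_1\cong\Lambda_5^\#/\Lambda_5.
\end{equation*}
The left side is killed by $s-1$.
The right side is cyclic over the discrete valuation ring $\calO_{E,5}[\zeta_5]$.
Hence both are $0$ or $\F_{25}$.
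The first case contributes 1.

In the second case $n_1\geq1$, and the classes of $\Lambda_1$ and $\Lambda_5$ are unique.
The group $\Aut(\Lambda_1)$ is parahoric with reductive quotient $\U_{n_1-1}\times\U_1$.
Its inverse volume is $(5^{n_1}-(-1)^{n_1})/6$, and the Kottwitz sign is $(-1)^{n_1-1}$.
There are six anti-isometries, and $\Aut(\Lambda_5,s)$ permutes them transitively.
So there is one class of pairs, whose group has index 6 in $\Aut(\Lambda_1)\times\Aut(\Lambda_5,s)$.
Altogether,
\begin{equation*}
O_5=1+(-1)^{n_1-1}\bigl(5^{n_1}-(-1)^{n_1}\bigr)=2-(-5)^{n_1}.
\end{equation*}
This formula is also correct for $n_1=0$.
\end{proof}

\begin{prop}\label{euler}
We have $h_n=1$ for $n\leq6$, and $h_7=-1$.
\end{prop}
\begin{proof}
In \eqref{br}, write $\gamma=ts=st$, where $t$ has 2-power order and $s$ has odd order.
Since 2 is invertible, $L$ is the orthogonal sum of the kernels of the irreducible factors of the minimal polynomial of $t$ over $E$.
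The possible factors of degree at most 7 are
\begin{equation*}
X\pm1,\qquad X^2+1,\quad X^2\pm\sqrt{-2}X-1,\qquad X^4\pm\sqrt{-2}X^2-1.
\end{equation*}
As in Lemma \ref{cent}, the kernels are arbitrary lattices over $E$, $\Q(\zeta_8)$ and $\Q(\zeta_{16})$, according to the degree.
Put $A_B(x)=\sum_na_n(B)x^n$, with $a_0(B)=1$.
Then
\begin{equation}\label{gen}
\sum_nh_nx^n\equiv A_E(x)^2\,A_{\Q(\zeta_8)}(x^2)^3\,A_{\Q(\zeta_{16})}(x^4)^2\pmod{x^8}.
\end{equation}

All fields involved are abelian, so the numbers $u_n(M)$ are computed from generalized Bernoulli numbers.
The ratios $u_i(M)/u_{i-1}(M)$ which we need are the following.
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
M&i=1&2&3&4&5&6&7\\\hline
E&\frac12&\frac1{24}&-\frac32&-\frac7{240}&\frac{57}2&\frac{31}{504}&-\frac{2763}2\\
E(\zeta_3)&\frac16&-\frac18&\frac56&&&&\\
\Q(\zeta_8)&\frac18&-\frac1{48}&\frac38&&&&
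\end{array}
\end{equation*}
For instance, the $L$-function of the quadratic character of $E$ takes the values $1,-3,57,-2763$ at $0,-2,-4,-6$.
The zeta functions of $\Q(\sqrt6)$ and $\Q(\sqrt2)$ take the values $\frac12$ and $\frac1{12}$ at $-1$.
We also have
\begin{equation*}
u_1(E(\zeta_5))=\tfrac1{10},\qquad u_1(E(\zeta_9))=\tfrac16,\qquad u_1(\Q(\zeta_{24}))=\tfrac1{24},\qquad u_1(\Q(\zeta_{16}))=\tfrac1{16}.
\end{equation*}
In the second of these, the odd characters of conductor dividing 9 contribute $\frac89$ to $L^{(2)}(0,\epsilon)$, and the two odd characters of conductor 72 contribute 12.

We apply Lemma \ref{orb} to $B=E$.
The terms are listed according to the part of the characteristic polynomial prime to $\Phi_1$, in the order $1$, $\Phi_3$, $\Phi_3^2$, $\Phi_3^3$, $\Phi_5$, $\Phi_3\Phi_5$, $\Phi_9$, omitting those whose degree is too large.
We have $a_1(E)=\frac12$ and
\begin{align*}
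a_2(E)&=\tfrac1{48}+\tfrac16=\tfrac3{16},\\
a_3(E)&=-\tfrac1{32}+\tfrac14=\tfrac7{32},\\
a_4(E)&=\tfrac7{7680}+\tfrac1{32}-\tfrac1{48}+\tfrac1{10}=\tfrac{57}{512},\\
a_5(E)&=\tfrac{133}{5120}-\tfrac9{64}-\tfrac3{32}+\tfrac7{20}=\tfrac{145}{1024},\\
a_6(E)&=\tfrac{589}{368640}+\tfrac{63}{5120}-\tfrac9{256}-\tfrac5{288}-\tfrac{23}{480}+\tfrac1{60}+\tfrac16=\tfrac{793}{8192},\\
a_7(E)&=-\tfrac{180823}{81920}+\tfrac{10773}{10240}+\tfrac{243}{512}-\tfrac{15}{64}-\tfrac{127}{320}+\tfrac7{40}+\tfrac14=-\tfrac{14531}{16384}.
\end{align*}
For $B=\Q(\zeta_8)$ we get
\begin{equation*}
a_1=\tfrac18,\qquad a_2=-\tfrac1{384}+\tfrac1{24}=\tfrac5{128},\qquad a_3=-\tfrac1{1024}+\tfrac3{64}=\tfrac{47}{1024},
\end{equation*}
and $a_1(\Q(\zeta_{16}))=\frac1{16}$.
Hence, modulo $x^8$,
\begin{align*}
A_E(x)^2&\equiv(1+x)\left(1+\tfrac58x^2+\tfrac{61}{128}x^4+\tfrac{435}{1024}x^6\right)-2x^7,\\
A_{\Q(\zeta_8)}(x^2)^3A_{\Q(\zeta_{16})}(x^4)^2&\equiv1+\tfrac38x^2+\tfrac{37}{128}x^4+\tfrac{221}{1024}x^6.
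\end{align*}
The product of the two even polynomials is $1+x^2+x^4+x^6$ modulo $x^8$.
So the right side of \eqref{gen} is $1+x+\cdots+x^6-x^7$.
\end{proof}

\begin{cor}\label{st}
There is an automorphic representation $\pi$ of $\U_7(E)$ such that $\pi_\infty$ is trivial, $\pi_2$ is the Steinberg representation, and $\pi_p$ is unramified for all odd $p$.
\end{cor}
\begin{proof}
Since $h_7<0$, some $\Aut(L)$ has nonzero cohomology in an odd degree.
The direct sum of the spaces $H^i(\Aut(L),\C)$ is a sum of continuous cohomology groups of components $\pi_2$, where $\pi$ is trivial at infinity and unramified outside 2.
The group of $\Q_2$-points of $\U_7(E)$ is the product of its compact center and $\operatorname{SU}_7(\Q_2)$.
By Casselman's theorem, its only irreducible unitary representation with cohomology in positive degree is the Steinberg representation.
See \cite[Chapters XI and XIII]{bw} for these facts.
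\end{proof}

\subsection{The eigenvalues of $\pi$ modulo 2}
Let $w$ be the place of $E$ above 2.

\begin{lem}\label{bc}
There is a conjugate self-dual cuspidal automorphic representation $\Pi$ of $\GL_7(\A_E)$, regular algebraic of weight zero, which is the base change of $\pi$ at all odd primes.
Its component $\Pi_w$ is an unramified twist of the Steinberg representation.
\end{lem}
\begin{proof}
The central character of $\pi$ is trivial, because $E$ has class number one.
As 7 is odd, $\pi$ extends to the unitary similitude group with trivial central character.
By \cite[Theorem A.1]{shin}, there is a conjugate self-dual isobaric sum $\Pi$ of unitary discrete automorphic representations which is the base change of $\pi$ at all odd primes.
It has the infinitesimal character of the trivial representation.

We compare the functional equation of the standard $L$-function of $\Pi$ with that of $\pi$, given by the doubling method \cite{lr}.
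They show that the products of the $\gamma$-factors at 2 and $\infty$ agree.
The representation $\pi_2$ is a subquotient of the principal series induced from $|\cdot|_w^3\otimes|\cdot|_w^2\otimes|\cdot|_w\otimes1$.
By the multiplicativity in \cite[Theorem 4]{lr}, its $\gamma$-factor equals
\begin{equation*}
\prod_{j=-3}^3\frac{1-2^{-s-j}}{1-2^{1-s-j}}=\frac{1-2^{-s-3}}{1-2^{4-s}}
\end{equation*}
up to an entire function without zeros.
This has infinitely many zeros on the line $\operatorname{Re}s=-3$.
The archimedean factors have only finitely many zeros and poles on that line.
Hence $\gamma(s,\Pi_w)$ has a zero there, and so $L(s,\Pi_w)$ has a pole there.

By \cite{mw}, each summand of $\Pi$ is a Speh representation built from $b$ copies of a unitary cuspidal representation of some $\GL_c$, where $bc\leq7$.
The component at $w$ of this cuspidal representation is generic and unitary.
Thus it is induced from twists by $|\det|^t$, with $|t|<\frac12$, of unitary square-integrable representations.
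Among the latter, only the unramified twists of the Steinberg representation of $\GL_a$, with $a\leq c$, have a nontrivial $L$-factor.
The resulting poles of $L(s,\Pi_w)$ satisfy
\begin{equation*}
\operatorname{Re}s>-\tfrac{a-1}2-\tfrac{b-1}2-\tfrac12.
\end{equation*}
A pole with real part $-3$ therefore forces $a+b>7$.
So $(a,b)$ is $(7,1)$ or $(1,7)$.

In the second case, $\pi_p$ is one-dimensional at the split primes.
Then $\pi$ is one-dimensional by strong approximation, which is false.
The first case is the assertion.
\end{proof}

\begin{prop}\label{nontriv}
There are an eigensystem $\theta$ of $\U_7(E)$ and an odd prime $p$ split in $E$ such that the restriction of $\theta$ to the Hecke ring at $p$ is not $\deg$.
\end{prop}
\begin{proof}
The Hecke eigenvalues of $\pi$ occur on a locally constant function on $X_{\U_7(E)}$ with algebraic values.
Scaling it and reducing modulo $\frakP$, we obtain an eigensystem $\theta$.
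Suppose that $\theta$ agrees with $\deg$ at every split prime.

By \cite{blggt,car}, there is a representation $r:\Gal(\overline{\Q}/E)\to\GL_7(\overline{\Q}_2)$ attached to $\Pi$ and $\frakP$, with the following properties.
At each $v\neq w$ it is unramified, and the eigenvalues of the geometric Frobenius are $q_v^3\alpha_{v,i}$.
Here $q_v$ is the norm of $v$, and the $\alpha_{v,i}$ are the Satake parameters of $\Pi_v$.
At $w$ it is semistable, its Hodge filtration jumps at $0,1,\ldots,6$ for both embeddings, and its Weil-Deligne representation corresponds to $\Pi_w$.

In particular, the monodromy operator $N$ on the filtered module of $r$ at $w$ has rank 6.
The eigenvalues of Frobenius on this module are $\beta,2\beta,\ldots,2^6\beta$, where $\beta$ is the eigenvalue on $\ker N$.
Since the Hodge and Newton numbers of the whole module agree, $\beta$ is a unit.
The line $\ker N$ thus has Newton number 0 and nonnegative Hodge number.
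By weak admissibility both are 0.
Hence the decomposition group $D_w$ stabilizes a line in $r$, and acts on it by an unramified character.

By our assumption and the Chebotarev density theorem, the reduction of $r$ has trivial semisimplification.
So the image of $r$ is a pro-2 group.
If $r(D_w)$ were a proper subgroup of it, then it would lie in an open subgroup of index 2.
This would give a quadratic extension of $E$ which is unramified outside $w$ and split at $w$.
There is none, since $E$ has class number one.

Thus the line is stable under $\Gal(\overline{\Q}/E)$.
The character on it is everywhere unramified, hence trivial.
Then $q_v^{-3}$ is a Satake parameter of $\Pi_v$.
This contradicts the bound $|\alpha_{v,i}|>q_v^{-1/2}$ of Jacquet-Shalika \cite{js} for the unitary cuspidal representation $\Pi$.
\end{proof}

\section{Proofs of the main results}\label{Proof}
\begin{proof}[Proof of Theorem \ref{main}]
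Let $g\leq6$.
By Proposition \ref{toG}, the eigenvalues of a Hecke eniform of 2-power level reduce to an eigensystem of $\U_g(D)$.
By Theorem \ref{eis}, this eigensystem is $\deg$.
So (1) implies (2), and (2) clearly implies (3).

Let $g\geq7$.
By Propositions \ref{nontriv} and \ref{up}, the group $\U_g(D)$ has an eigensystem $\theta\neq\deg$.
Proposition \ref{fromG} gives a Hecke eigenform $F\in S_k(\Sp_{2g}(\Z))$ with $\lambda_F(T)\equiv\theta(T)^q$.
The $q$-th power map is injective on $\F$ and fixes $\deg T$.
Hence $F$ does not satisfy \eqref{cong}, and (3) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{nil}]
The forms with Fourier coefficients in $\Z_{(2)}$ make up a free $\Z_{(2)}$-module $\Lambda$ of rank $d$, which is stable under $T(p)$ for odd $p$.
A symplectic similitude with multiplier $p^2$ is $p$ times a symplectic matrix.
Hence $T(p)^2$ acts as a power of $p$ times an element of $\calH_g$ of degree $\prod_{i=1}^g(1+p^i)^2$.
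This degree is even.
By Theorem \ref{main}, all eigenvalues of $T(p)$ vanish modulo $\frakP$.
So the $T(p)$ are commuting nilpotent operators on the $d$-dimensional space $\Lambda/2\Lambda$.
Any product of $d$ of them therefore maps $\Lambda$ into $2\Lambda$, and we apply this $t$ times.
\end{proof}

\end{document}
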